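# Approximate Spectral Synthesis and Cyclicity: An Approximation Theorem and Two Counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Nikolski's conjecture on approximate spectral synthesis. In a weighted Hardy space with a nondecreasing weight, we construct an invariant subspace of the adjoint shift that is not a lower limit of finite-dimensional invariant subspaces. Our approximation theorem shows that such an example requires a failure of pointwise domination: in any separable reproducing kernel Hilbert space, a closed subspace that is stable under domination is recovered from finite zero sets. This proves the conjecture for all Hilbert spaces with a contractive shift, and for the Hardy and Bergman spaces of the ball and polydisk. We also answer Question 3 of Brown and Shields in the negative. For every $1<p<2$, a function in the disk algebra can be uniformly close to $1$ and still be a noncyclic vector of $\ell^p_A$.

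## 1. Introduction

### 1.1. Invariant subspaces and finite zero sets

Write $\mathbb D$ for the unit disk and $\mathbb T$ for the unit circle. Let $X$ be a Banach space of analytic functions on $\mathbb D$ on which the point evaluations and the shift $Sf=zf$ are bounded. The closure of the polynomial multiples of $f$ is denoted by $[f]$, and $f$ is *cyclic* if $[f]=X$. Invariant subspaces are always closed.

Our examples live in the spaces $H^2(\omega)$ and $\ell^p_A$, with norms
$$
\|f\|_\omega=\Big(\sum_{n\ge0}|\hat f(n)|^2\omega(n)^2\Big)^{1/2},
\qquad
|f|_p=\Big(\sum_{n}|\hat f(n)|^p\Big)^{1/p}.
$$
We use $|\cdot|_p$ also for Fourier series in one or several variables, and $\|\cdot\|_\infty$ for the supremum norm. A weight $\omega$ is *admissible* if it is nondecreasing and polynomially bounded, $\omega(0)=1$, and $\omega(n+1)/\omega(n)\to1$.

In a Hilbert function space $H$, let $k_\lambda$ be the reproducing kernel at $\lambda$. For a finite set $Z$, put
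$$
E_Z=\operatorname{span}\{k_\lambda:\lambda\in Z\}.
$$
The kernels are eigenvectors of $S^*$, and $E_Z^\perp$ consists of the functions vanishing on $Z$.

An $S^*$-invariant subspace need not contain any eigenvector. In the Hardy space, take $\theta(z)=\exp\big(-\frac{1+z}{1-z}\big)$ and consider $(\theta H^2)^\perp$. This subspace is nevertheless a limit of finite-dimensional ones. With $r_n=1-1/n$, the Blaschke products $\theta_n=\big(\frac{r_n-z}{1-r_nz}\big)^n$ converge to $\theta$ in $H^2$, and the projections onto $(\theta_nH^2)^\perp$ converge strongly to the projection onto $(\theta H^2)^\perp$.

The *lower limit* of a sequence of subspaces is
$$
\liminf E_n=\{x:\operatorname{dist}(x,E_n)\to0\}.
$$
In 1978 Nikolski [Ni78] conjectured that this kind of approximation is available in every space $X$ as above. In the Hilbert space case his conjecture reads as follows.

> Every $S^*$-invariant subspace is the lower limit of a sequence of finite-dimensional $S^*$-invariant subspaces.

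This property is called *weak approximate spectral synthesis* [Sh00, LLZ26]. We will relate it to a question of Brown and Shields [BS84, Question 3], posed for spaces $X$ in which the polynomials are dense.

> If $f,g\in X$, $g$ is cyclic, and $|f|\ge|g|$ on $\mathbb D$, must $f$ be cyclic?

### 1.2. The counterexamples and the approximation theorem

Both problems have negative answers.

**Theorem 1.1.** *There are an admissible weight $\omega$ and a function $f\in H^2(\omega)$ such that $[f]^\perp$ is not the lower limit of any sequence of finite-dimensional $S^*$-invariant subspaces.*

**Theorem 1.2.** *Let $1<p<2$ and $0<\varepsilon<1$. There is a function $f$ in the disk algebra with $\|f-1\|_\infty\le\varepsilon$ and $|f-1|_p\le\varepsilon$ that is not cyclic in $\ell^p_A$. Moreover, the two-sided translates of $\hat f$ do not span a dense subspace of $\ell^p(\mathbb Z)$.*

The function in Theorem 1.2 dominates the cyclic constant $1-\varepsilon$. The range of exponents is exact for such functions. An invertible element of the disk algebra that lies in $\ell^1_A$ is cyclic there by Wiener's lemma. Every invertible element of the disk algebra is cyclic in $H^2$, hence in $\ell^p_A$ for $2\le p<\infty$.

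**Control of the weight.** Theorem 5.1 shows that the weight in Theorem 1.1 can be taken within an arbitrarily slowly growing factor of $(n+1)^s$, for any $s>1/2$. It also gives Hilbert space counterexamples to Question 3 in which $\|S^n\|$ tends to infinity as slowly as we wish. By Corollary 3.3 and its proof, a power bounded weighted shift admits no such example.

**Approximation under domination.** Call a closed subspace $M$ of a Hilbert function space $H$ *solid* if
$$
f\in M,\quad h\in H,\quad |h|\le|f|\text{ pointwise}\quad\Longrightarrow\quad h\in M .
$$

**Theorem 1.3.** *Let $H$ be a separable reproducing kernel Hilbert space on any set, and let $M\subset H$ be solid. There are finite sets $Z_n$ with $M^\perp=\liminf E_{Z_n}$.*

In particular, Nikolski's conjecture holds in every Hilbert space of analytic functions on $\mathbb D$ whose shift is polynomially bounded. Corollary 3.3 lists further cases.

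### 1.3. Earlier work on approximate synthesis

For $H^2$, the conjectured description follows from the work of Douglas, Shapiro, and Shields [DSS70]. Shimorin [Sh00] proved it for the Bergman space. Luo and Richter [LR15] raised the corresponding questions for the Dirichlet space, and Yilmaz [Yi18] treated the functions whose derivative lies in $H^2$. Chen, Fang, and Guo [CFG26] settled the Dirichlet case while disproving the Brown–Shields conjecture on boundary zeros, which is Question 12 of [BS84].

The closest general result is due to Lin, Lu, and Zu [LLZ26]. They prove weak approximate spectral synthesis when the shift is a hyponormal contraction. Theorem 1.3 removes hyponormality and also applies in several variables.

Our method for Theorem 1.3 comes from [CFG26]. There a boundary integral special to the Dirichlet space is discretized, and a zero set is selected with determinantal probabilities. The averaging identity behind that selection goes back to Lyons [Ly03] and to Dereziński, Khanna, and Mahoney [DKM20]. We keep the selection and replace the boundary integral by a separation argument.

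### 1.4. Domination and the closure of translates

Question 3 has a positive answer in the Hardy and Bergman spaces. Richter and Sundberg [RS91] answered it positively in harmonically weighted Dirichlet spaces, and related results for weighted Besov spaces appear in [APRSS24]. Borichev and Hedenmalm [BH97] constructed noncyclic Bergman functions whose reciprocals belong to the same space. Those functions cannot be bounded away from zero.

Lev and Olevskii [LO11] proved that, for $1<p<2$, the zero set of the Fourier transform does not determine cyclicity in $\ell^p(\mathbb Z)$. Their sequences are summable, so Wiener's lemma forces the noncyclic one to have a nonempty zero set. In Theorem 1.2 the transform is continuous and has no zeros. Corollary 6.2 gives the same conclusion on the line.

Several classical devices enter the proofs. Section 4 uses the resolvent method associated with Carleman and Domar [Do75]; see [RoS02] for the relation between rational approximation and continuation. Section 5 is related to Domar's use of irregular weights to solve convolution equations [Do81]. Section 6 pairs an average of lacunary terms with a Riesz-type product, as is done in [LO11].

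### 1.5. Proof structure

Section 2 describes the arguments, and Section 3 proves Theorem 1.3. Sections 4 and 5 together prove Theorem 1.1. Section 6 proves Theorem 1.2 and can be read independently. We do not decide Question 3 in $\ell^p_A$ for $p>2$, or Nikolski's conjecture in $\ell^p_A$ for $p\ne2$.

## 2. Overview of the proof

### 2.1. Selecting one zero set

Fix $f\in M$ and $\varphi\in M^\perp$. We want $E_Z$ to be almost orthogonal to $f$ and almost to contain $\varphi$. Solidity lets us approximate $\varphi$ by a sum $\sum c_ik_{\lambda_i}$ for which $\sum|c_if(\lambda_i)|$ is small. The span of all these kernels may be too large. A determinantal average over their subsets controls both errors, so one subset meets both requirements.

### 2.2. Keeping an annihilator in the limit

The counterexample in [CFG26] is a norm limit. Its noncyclicity is certified by orthogonality relations and a normalization that survive the limit, although the zeros responsible for them become negligible.

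We follow this principle with pairs $(f_k,\Lambda_k)$, where $f_k$ is a polynomial and $\Lambda_k$ is a functional. Both sequences converge in norm, and
$$
\Lambda_k(1)=1,\qquad \Lambda_k(z^jf_k)\longrightarrow0\quad(j\ge0).
$$
The limit function is then noncyclic. Here the polynomials $f_k$ have no zeros in the closed disk, and the full set of relations holds only in the limit.

In $H^2(\omega)$, each step moves the error to higher frequencies, where an increase of the weight makes the next correction small. In $\ell^p_A$, the same purpose is served by polynomials whose supremum norm is much smaller than their coefficient norm.

### 2.3. From the annihilator to the failure of synthesis

A lower limit may interlace several sequences of subspaces, so the absence of zeros of $f$ does not by itself prove Theorem 1.1. We show that, when $\sum\omega(n)^{-2}<\infty$, every vector in a proper lower limit has a generating series that continues across an arc of $\mathbb T$. Our annihilator has gaps that exclude such a continuation.

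## 3. Finite zero sets for solid subspaces

We first record the averaging estimate, and then choose the vectors to which it is applied. The orthogonal projection onto a subspace $E$ is written $\Pi_E$.

### 3.1. Averaging over subsets

The identity (3.3) below is the determinantal formula used in [CFG26]. We include a short proof.

**Lemma 3.1.** *Let $v_1,\dots,v_m\in H$ and define $V:\mathbb C^m\to H$ by $Vy=\sum y_iv_i$. For $A\subset\{1,\dots,m\}$, let $F_A=\operatorname{span}\{v_i:i\in A\}$. There are probabilities $\pi_A$ such that, for all $h\in H$ and $y\in\mathbb C^m$,*
$$
\sum_A\pi_A\operatorname{dist}(h,F_A)^2\le\|h-Vy\|^2+\|y\|^2, \tag{3.1}
$$
$$
\sum_A\pi_A\|\Pi_{F_A}h\|^2\le\|V^*h\|^2. \tag{3.2}
$$

*Proof.* Let $\Gamma=V^*V$, with principal submatrices $\Gamma_A$. Put $\pi_A=\det\Gamma_A/\det(I+\Gamma)$, where the empty determinant is $1$. Expansion of $\det(I+\Gamma)$ in principal minors shows that these nonnegative numbers sum to one.

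The Gram determinant of $h$ and the vectors $v_i$, $i\in A$, equals $\operatorname{dist}(h,F_A)^2\det\Gamma_A$. The same expansion therefore gives
$$
\sum_A\operatorname{dist}(h,F_A)^2\det\Gamma_A
=\det\begin{pmatrix}\|h\|^2&(V^*h)^*\\ V^*h&I+\Gamma\end{pmatrix}.
$$
Taking the Schur complement, we obtain
$$
\sum_A\pi_A\operatorname{dist}(h,F_A)^2
=\|h\|^2-\langle(I+\Gamma)^{-1}V^*h,V^*h\rangle. \tag{3.3}
$$
The right side is the minimum over $y$ of $\|h-Vy\|^2+\|y\|^2$, which proves (3.1). Subtracting (3.3) from $\|h\|^2$ and using $(I+\Gamma)^{-1}\le I$ proves (3.2). ∎

### 3.2. Joint bounds for the two errors

**Proposition 3.2.** *Let $M$ be solid, $f\in M$, and $\varphi_1,\dots,\varphi_n\in M^\perp$. For every $\delta>0$ there is a finite set $Z$ with*
$$
\|\Pi_{E_Z}f\|^2+\sum_{j=1}^n\operatorname{dist}(\varphi_j,E_Z)^2\le\delta .
$$

*Proof.* Put $\tau=\delta/(4n)$. Let $K$ be the set of finite sums $\sum c_ik_{\lambda_i}$ with $\sum|c_if(\lambda_i)|\le\tau$. This set is convex and balanced.

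We claim that its closure contains $M^\perp$. Otherwise, separation gives $\varphi\in M^\perp$ and $h\in H$ such that $|\langle h,\varphi\rangle|>1$ and $|\langle h,\psi\rangle|\le1$ for all $\psi\in K$. Testing with multiples of one kernel gives $\tau|h(\lambda)|\le|f(\lambda)|$ at every point, including the zeros of $f$. Solidity yields $h\in M$, which contradicts $\langle h,\varphi\rangle\ne0$.

Fix $j$. Choose $\psi_j=\sum_i c_ik_{\lambda_i}\in K$, with all $c_i\neq0$, such that $\|\varphi_j-\psi_j\|^2\le\tau$. Take $\gamma>0$ with $\gamma\sum|c_i|\le\tau$, and set
$$
t_i=\frac{|c_i|}{|f(\lambda_i)|+\gamma},\qquad
v_i=\sqrt{t_i}\,k_{\lambda_i},\qquad y_i=\frac{c_i}{\sqrt{t_i}}.
$$
Then
$$
\psi_j=\sum_i y_iv_i,\qquad \sum_i|y_i|^2\le2\tau,\qquad
\sum_i|\langle f,v_i\rangle|^2\le\tau .
$$

Concatenate the $n$ lists of vectors, allowing repetitions, and apply Lemma 3.1. By (3.2), the mean of $\|\Pi_{F_A}f\|^2$ is at most $n\tau$. By (3.1), the mean of each $\operatorname{dist}(\varphi_j,F_A)^2$ is at most $3\tau$. For some $A$, the sum of these quantities is therefore at most $4n\tau=\delta$. The space $F_A$ has the form $E_Z$. ∎

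*Proof of Theorem 1.3.* Let $(\varphi_j)$ be dense in $M^\perp$. Let $(g_n)$ list a countable dense subset of $M$, with each member repeated infinitely often. Apply Proposition 3.2 to $g_n$ and $\varphi_1,\dots,\varphi_n$ with $\delta=1/n$, and call the resulting set $Z_n$.

The lower limit of $E_{Z_n}$ is closed and contains every $\varphi_j$, so it contains $M^\perp$. Conversely, let $x$ belong to the lower limit, and let $g$ be one of the listed vectors. Along the indices with $g_n=g$,
$$
\langle x,g\rangle=\lim\langle\Pi_{E_{Z_n}}x,g\rangle
=\lim\langle x,\Pi_{E_{Z_n}}g\rangle=0 .
$$
Hence $x\in M^\perp$. ∎

### 3.3. Spaces with approximate synthesis

In several variables, invariance and the notation $[f]$ refer to all the coordinate multipliers.

**Corollary 3.3.** *Let $H$ be one of the following:*

1. *a Hilbert space of analytic functions on $\mathbb D$ whose shift is polynomially bounded, for instance a contraction or a power bounded weighted shift;*
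2. *the Hardy or Bergman space of the ball or polydisk in $\mathbb C^d$;*
3. *a harmonically weighted Dirichlet space $\mathcal D(\mu)$, where $\mu$ is a finite positive measure on $\mathbb T$.*

*For every invariant subspace $M$ there are finite sets $Z_n$ with $M^\perp=\liminf E_{Z_n}$. If $M=[f]$, they can be chosen so that $\Pi_{E_{Z_n}}\to\Pi_{M^\perp}$ strongly.*

*Proof.* We check that $f,h\in H$ and $|h|\le|f|$ imply $h\in[f]$. This makes every invariant subspace solid. In case 3, this implication is [RS91, Corollary 5.5].

In cases 1 and 2, assume $f\ne0$. The quotient $h/f$ extends to a holomorphic function bounded by one. The Fejér means $P_n$ of its homogeneous expansion are bounded by one and converge to it pointwise. Thus $P_nf$ is bounded in $H$ and converges weakly to $h$.

Contractions are polynomially bounded by von Neumann's inequality. A power bounded shift on $H^2(\omega)$ becomes a contraction for the equivalent weight $\sup_{j\ge n}\omega(j)$. This justifies the examples in case 1.

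If $M=[f]$, take $g_n=f$ for every $n$ in the preceding proof. For each polynomial $P$, the functions $P\cdot(f-\Pi_{E_{Z_n}}f)$ vanish on $Z_n$ and converge to $Pf$. Hence $\Pi_{E_{Z_n}}$ tends strongly to zero on $M$. It tends to the identity on $M^\perp$ as before. ∎

## 4. Analytic continuation in a proper lower limit

We now find a property shared by all vectors in a proper lower limit. One nonzero weak limit of functions orthogonal to $E_n$ will supply a common region of continuation.

For $\varphi\in H^2(\omega)$, with $\omega$ admissible, define
$$
C_\varphi(\lambda)=\Big\langle\frac1{\lambda-z},\varphi\Big\rangle
=\sum_{k\ge0}\frac{\langle z^k,\varphi\rangle}{\lambda^{k+1}},
\qquad|\lambda|>1 .
$$

**Proposition 4.1.** *Let $\omega$ be admissible, with $\sum\omega(n)^{-2}<\infty$. Let $E_n$ be finite-dimensional $S^*$-invariant subspaces with $\liminf E_n\ne H^2(\omega)$. If $\varphi_n\in E_n$ converge weakly to $\varphi$, then $C_\varphi$ continues analytically to a neighborhood of some point of $\mathbb T$.*

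*Proof.* Constants in this proof do not depend on $n$. The norms $\|\varphi_n\|_\omega$ are bounded by weak convergence.

*A common region without zeros.* Choose $x\notin\liminf E_n$ and put $h_n=x-\Pi_{E_n}x$. After passing to a subsequence, $\|h_n\|_\omega$ is bounded below and $h_n$ converges weakly to some $h$. Since $\langle h_n,x\rangle=\|h_n\|_\omega^2$, we have $h\ne0$.

The condition $\sum\omega(n)^{-2}<\infty$ makes the inclusion of $H^2(\omega)$ in the disk algebra compact. Thus $h_n\to h$ uniformly on $\overline{\mathbb D}$. Choose $\zeta\in\mathbb T$ with $h(\zeta)\ne0$. There are $c>0$ and an open disk $U$ centered at $\zeta$, of radius less than one, such that
$$
|h_n|\ge c\quad\text{on }U\cap\overline{\mathbb D} \tag{4.1}
$$
for all large $n$.

*Rational continuation.* Let $T_n$ be the operator induced by $S$ on the finite-dimensional quotient $H^2(\omega)/E_n^\perp$. The functional $\Lambda_n=\langle\cdot,\varphi_n\rangle$ passes to this quotient. By the Neumann series, the rational function
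$$
C_n(\lambda)=\Lambda_n\big((\lambda-T_n)^{-1}1\big)
$$
agrees with $C_{\varphi_n}$ near infinity, and hence for all $|\lambda|>1$.

Suppose that $\lambda\in\overline{\mathbb D}$ is an eigenvalue of $T_n$. Then some nonzero bounded functional $\ell$ vanishes on $E_n^\perp$ and satisfies $\ell(zg)=\lambda\ell(g)$. By density of the polynomials, $\ell$ is a multiple of evaluation at $\lambda$. Hence $h_n(\lambda)=0$. In view of (4.1), $C_n$ has no poles in $U$.

*Bounds on the two sides of the circle.* Polynomial growth of $\omega$ gives an integer $m\ge1$ with
$$
|C_n(\lambda)|\le C(|\lambda|-1)^{-m},\qquad 1<|\lambda|<2 .
$$
The backward shift $Bg=(g-g(0))/z$ is a contraction because $\omega$ is nondecreasing. For $\lambda\in U\cap\mathbb D$, the function
$$
g_{n,\lambda}=\frac{h_n-h_n(\lambda)}{z-\lambda}=\sum_{k\ge0}\lambda^kB^{k+1}h_n
$$
therefore has norm at most $C/(1-|\lambda|)$. Modulo $E_n^\perp$, the product $(\lambda-z)g_{n,\lambda}$ is the constant $h_n(\lambda)$. Thus $h_n(\lambda)C_n(\lambda)=\Lambda_n(g_{n,\lambda})$. Together with (4.1) and the exterior bound, this yields
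$$
|C_n(\lambda)|\le C\,\big||\lambda|-1\big|^{-m},\qquad\lambda\in U\setminus\mathbb T .
$$

The subharmonic functions $|C_n|^{1/(2m)}$ now have a common area-integrable majorant on $U$. The area mean inequality bounds them uniformly on compact subsets of $U$. By Montel's theorem, a subsequence of $C_n$ converges to a holomorphic function on $U$. Weak convergence of $\varphi_n$ identifies this function with $C_\varphi$ where $|\lambda|>1$. ∎

## 5. Constructing the counterexample in a weighted Hardy space

We choose the function, its annihilator, and the weight together. The following statement contains Theorem 1.1.

**Theorem 5.1.** *Let $w$ be an admissible weight, let $\rho:\{0,1,\dots\}\to[2,\infty)$ be nondecreasing and unbounded, and let $0<\varepsilon<1$. There are an admissible weight $\omega$ with $w\le\omega\le\rho w$ and a noncyclic $f\in H^2(\omega)$ with*
$$
\|f-1\|_\omega\le\varepsilon,\qquad|f-1|_1\le\varepsilon,
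$$
*which have the following further properties.*

1. *If $\sum w(n)^{-2}<\infty$, the only lower limit of finite-dimensional $S^*$-invariant subspaces that contains $[f]^\perp$ is the whole space.*
2. *If $w\equiv1$, then $\|S^n\|\le\rho(n)$ for every $n$.*

### 5.1. The scales and the weight

Replacing $\rho(n)$ by $\min\{\rho(n),n+2\}$, we may assume that $\rho$ is polynomially bounded. We choose positive integers $N_1,N_2,\dots$ in order. Put $N_0=\sigma_0=0$ and $\sigma_k=N_1+\dots+N_k$. With empty products equal to one, define
$$
a_k=\frac{\varepsilon2^{-k}}{w(N_k)J_1\cdots J_{k-2}},
\qquad J_k=\frac{8^k}{a_1\cdots a_k}\qquad(k\ge1). \tag{5.1}
$$
Then $a_k\le\varepsilon2^{-k}$ and $J_k>1$. Moreover, $J_k$ is the product of $w(N_k)$ and a number determined by the earlier choices. Since $w$ is polynomially bounded, every sufficiently large $N_k$ satisfies
$$
N_k\ge k(1+\sigma_{k-1}),\qquad
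\rho(N_k)\ge J_1\cdots J_{k-1},\qquad
J_k^{1/N_k}\le1+\frac1k. \tag{5.2}
$$
If $w\equiv1$, then $J_k$ does not depend on $N_k$, and we also require
$$
\min\{1,j/N_k\}\log J_k\le2^{-k}\log\rho(j)\qquad(j\ge0). \tag{5.3}
$$
This holds for large $N_k$, as one sees by treating $j\le\sqrt{N_k}$ and $j>\sqrt{N_k}$ separately.

For $k\ge1$, let
$$
v_k(n)=\begin{cases}
1,&n\le N_{k+1},\\
J_k^{(n-N_{k+1})/N_k},&N_{k+1}\le n\le N_{k+1}+N_k,\\
J_k,&n\ge N_{k+1}+N_k,
\end{cases}
\qquad\omega=w\prod_{k\ge1}v_k .
$$
The intervals on which the factors increase are disjoint. By (5.2), $\omega(n+1)/\omega(n)\to1$. For $N_k\le n\le N_{k+1}$ we have $\omega(n)/w(n)\le J_1\cdots J_{k-1}\le\rho(n)$. Thus $\omega$ is admissible and $w\le\omega\le\rho w$. The definitions also give
$$
a_k\,\omega(N_k)=\varepsilon2^{-k},\qquad
\omega(N_{k+1}+N_k)\ge J_k\,\omega(N_{k+1}). \tag{5.4}
$$
If $w\equiv1$, then (5.3) gives
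$$
\|S^j\|=\sup_n\frac{\omega(n+j)}{\omega(n)}
\le\prod_kJ_k^{\min\{1,j/N_k\}}\le\rho(j). \tag{5.5}
$$

### 5.2. The function and its annihilator

Start with $f_0=\Phi_0=R_0=1$, and define Laurent polynomials by
$$
f_k=f_{k-1}+a_kz^{N_k},\qquad D_k=-a_k^{-1}z^{-N_k}R_{k-1},
$$
$$
\Phi_k=\Phi_{k-1}+D_k,\qquad R_k=f_{k-1}D_k .
$$
The term $D_k$ cancels the previous error $R_{k-1}$ and leaves the new error $R_k$.

**Lemma 5.2.** *For $k\ge1$ the following hold.*

1. *$R_k$ involves only powers $z^{-n}$ with $N_k\le n\le\sigma_k$, and $|R_k|_1\le4^{-k}J_k$.*
2. *$D_k$ involves only powers $z^{-n}$ with $N_k+N_{k-1}\le n\le\sigma_k$. Its coefficient at $z^{-\sigma_k}$ has modulus at least one.*
3. *$f_k\Phi_k-R_k$ involves only strictly positive powers of $z$.*

*Proof.* The ranges of exponents follow by induction, since $f_{k-1}$ has degree $N_{k-1}$. Because $f_{k-1}(0)=1$, the coefficient of $z^{-\sigma_k}$ in both $D_k$ and $R_k$ is $(-1)^k/(a_1\cdots a_k)$. The bound $|f_{k-1}|_1\le2$ gives
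$$
|R_k|_1\le\frac{2^k}{a_1\cdots a_k}=4^{-k}J_k .
$$
Finally, $a_kz^{N_k}D_k=-R_{k-1}$, so
$$
f_k\Phi_k-R_k=(f_{k-1}\Phi_{k-1}-R_{k-1})+a_kz^{N_k}\Phi_{k-1}.
$$
The last term has only positive powers because $N_k>\sigma_{k-1}$. Induction proves the third assertion. ∎

### 5.3. Passing to the limit

*Proof of Theorem 5.1.* By (5.4), $f_k$ converges in $H^2(\omega)$ to
$$
f=1+\sum_{k\ge1}a_kz^{N_k},
$$
and $\|f-1\|_\omega$ and $|f-1|_1$ are at most $\varepsilon$.

Let $\Lambda_k(g)$ be the constant coefficient of $g\Phi_k$. Lemma 5.2, monotonicity of $\omega$, and (5.4) give, for $k\ge1$,
$$
\|\Lambda_{k+1}-\Lambda_k\|
\le\frac{|D_{k+1}|_1}{\omega(N_{k+1}+N_k)}
\le\frac{4^{-k}J_k}{a_{k+1}J_k\,\omega(N_{k+1})}
=\frac{2^{1-k}}\varepsilon .
$$
Thus $\Lambda_k$ converges in norm to a functional $\Lambda=\langle\cdot,\varphi\rangle$, with $\Lambda(1)=1$.

For $j\ge0$, the number $\Lambda_k(z^jf_k)$ is the coefficient of $z^{-j}$ in $R_k$. It vanishes as soon as $N_k>j$. Therefore $\Lambda(z^jf)=0$ for all $j\ge0$. Hence $0\ne\varphi\in[f]^\perp$, and $f$ is not cyclic. Assertion 2 is (5.5).

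It remains to prove assertion 1. Put $c_n=\Lambda(z^n)$. Then $|c_n|\le\|\Lambda\|\omega(n)$. The polynomials $D_k$ have disjoint spectra, so $|c_{\sigma_k}|\ge1$. The series $\sum c_nx^n$ consequently has radius of convergence one.

If $N_k\le n<N_{k+1}$, every index $j\le n$ with $c_j\ne0$ lies in $[0,\sigma_{k-1}]\cup[N_k,\sigma_k]$. By (5.2), there are at most $2(1+\sigma_{k-1})\le2n/k$ such indices. The nonzero coefficients thus have density zero.

Fabry's gap theorem states that a power series of radius one whose nonzero coefficients have density zero cannot be continued across any point of $\mathbb T$ [Re98, Chapter 11]. It follows that $C_\varphi$ has no such continuation. If $\sum w(n)^{-2}<\infty$, Proposition 4.1 applies to $\omega$. Every lower limit of finite-dimensional $S^*$-invariant subspaces that contains $\varphi$ is then the whole space. ∎

*Proof of Theorem 1.1.* Apply Theorem 5.1 with $w(n)=n+1$. Since $f\ne0$, the subspace $[f]^\perp$ is proper, and assertion 1 shows that it is not such a lower limit. ∎

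Proposition 4.1 assumes only weak convergence of $\varphi_n$. The conjecture therefore remains false if lower limits are defined by weak convergence.

## 6. Constructing the counterexample in $\ell^p_A$

Fix $1<p<2$, and let $q>2$ be the conjugate exponent. The space is now prescribed, so we cannot adjust a weight to make the corrections small. We instead control all the products $f^m\phi$ at once. For trigonometric polynomials $f,\phi$, in any number of variables, and $r>0$, put
$$
\mathcal E_r(f,\phi)=\sum_{m\ge1}\frac{r^m}{m!}\,|f^m\phi|_q^q .
$$
We will use the inequalities
$$
|uv|_q\le|u|_1|v|_q,\qquad|v|_q\le|v|_2\le\|v\|_\infty . \tag{6.1}
$$
The first shows that $\mathcal E_r(f,\phi)$ is finite.

### 6.1. The correction step

The next proposition bounds the change in $\phi$ by the current value of $\mathcal E$. It also makes the next value as small as we wish.

**Proposition 6.1.** *Let $f$ be an analytic polynomial and $\phi$ a trigonometric polynomial on $\mathbb T$. Let $0<\eta\le1$ and $r,\delta>0$. There are an analytic polynomial $g$ and a trigonometric polynomial $\psi$ such that*
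$$
\|g-f\|_\infty\le\eta,\qquad|g-f|_p\le\eta,\qquad\hat\psi(0)=\hat\phi(0),
$$
$$
|\psi-\phi|_q^q\le\mathcal E_{\eta^{-q}}(f,\phi),\qquad\mathcal E_r(g,\psi)<\delta .
$$

*Proof.* We work first on $\mathbb T^{n+1}$, with $n$ to be chosen. Constants $C$ depend only on $f$, $\eta$, and $p$.

*The two auxiliary polynomials.* For each power of two $L$, there is a Rudin–Shapiro polynomial $Q(x)=\sum_{k=1}^L\pm x^k$ with $|Q|^2\le2L$ on $\mathbb T$ [Ru59]. Put
$$
u=\eta\,n^{1/q}L^{-1/p}Q,\qquad b=\eta^{-1}n^{-1/q}L^{-1/q}\,\overline Q .
$$
Since $p<2$, we can choose $L$, depending on $n$, so that $\|u\|_\infty\le\eta$. Both $u$ and $b$ have mean zero. Their product $ub=|Q|^2/L$ has mean one and is bounded by $2$. Also
$$
|u|_p=\eta\,n^{1/q},\qquad|b|_q^q=\eta^{-q}/n .
$$
In the variables $(z,x_1,\dots,x_n)$, define
$$
F=f(z)+\frac1n\sum_{j=1}^nu(x_j),\qquad
\Psi=\phi(z)\prod_{j=1}^n\big(1-f(z)b(x_j)\big).
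$$
Then $\|F-f\|_\infty\le\eta$ and $|F-f|_p=\eta$. The constant coefficient of $\Psi$ is $\hat\phi(0)$. When the product is expanded, different subsets of the variables $x_j$ give disjoint spectra. Hence
$$
|\Psi-\phi|_q^q
=\sum_{m=1}^n\binom nm\Big(\frac{\eta^{-q}}n\Big)^m|f^m\phi|_q^q
\le\mathcal E_{\eta^{-q}}(f,\phi). \tag{6.2}
$$

*An estimate for one factor.* For $G(z,x)=\sum_kG_k(z)x^k$, use the mixed norm
$$
\|G\|_*=\Big(\sum_k|G_k|_1^q\Big)^{1/q}.
$$
It satisfies $\|h(z)v(x)\|_*=|h|_1|v|_q$ and $\|h(z)G\|_*\le|h|_1\|G\|_*$. For $s\in\mathbb C$, let
$$
G^s(z,x)=e^{s(f(z)+u(x))}\big(1-f(z)b(x)\big).
$$
We claim that
$$
\|G^s\|_*^q\le\exp\big(C/n+C|s|^p\big). \tag{6.3}
$$
Expanding $e^{su}$ gives
$$
G^s=e^{sf}\Big(1-fb+\sum_{k\ge1}\frac{s^k}{k!}\,u^{k-1}(u-f\,ub)\Big). \tag{6.4}
$$
By (6.1) and the uniform bounds on $u$ and $ub$,
$$
\|u^{k-1}(u-f\,ub)\|_*\le1+2|f|_1\qquad(k\ge1).
$$

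Suppose first that $|s|\le1$. The mean in $x$ of the bracket in (6.4) differs from $1-sf$ by at most $C|s|^2$ in the norm $|\cdot|_1$. Multiplication by $e^{sf}$ cancels the linear term, so the mean $G^s_0$ satisfies $|G^s_0|_1\le1+C|s|^2$. The remaining part satisfies $\|G^s-G^s_0\|_*\le C(|b|_q+|s|)$. Therefore
$$
\|G^s\|_*^q\le1+C\big(|s|^2+1/n+|s|^q\big),
$$
which gives (6.3) because $p<2<q$. If $|s|>1$, then (6.4) gives $\|G^s\|_*\le e^{C|s|}$, and (6.3) follows again.

*All powers of $F$.* For $t\in\mathbb C$,
$$
e^{tF}\Psi=\phi(z)\prod_{j=1}^nG^{t/n}(z,x_j).
$$
Apply the first inequality in (6.1) to the coefficient of each monomial in $x_1,\dots,x_n$, and sum the $q$th powers. Together with (6.3), this gives
$$
|e^{tF}\Psi|_q\le|\phi|_q\,\|G^{t/n}\|_*^n\le K\exp(\gamma_n|t|^p),
\qquad\gamma_n=Cn^{1-p},
$$
where $K$ does not depend on $n$. Since $p>1$, we have $\gamma_n\to0$.

The map $t\mapsto e^{tF}\Psi$ is entire for the norm $|\cdot|_q$, with Taylor coefficients $F^m\Psi/m!$. Cauchy's estimate on the circle $|t|=(m/\gamma_n)^{1/p}$, followed by $m!\le m^m$, gives
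$$
|F^m\Psi|_q\le K\,m!\,e^m\Big(\frac{\gamma_n}m\Big)^{m/p}
\le K\big(e\gamma_n^{1/p}\big)^m(m!)^{1/q}\qquad(m\ge1).
$$
Consequently,
$$
\mathcal E_r(F,\Psi)\le K^q\sum_{m\ge1}\big(re^q\gamma_n^{q/p}\big)^m\longrightarrow0
\qquad(n\to\infty).
$$
Fix $n$ with $\mathcal E_r(F,\Psi)<\delta$.

*Return to one variable.* Obtain $g_N$ and $\psi_N$ from $F$ and $\Psi$ by substituting $x_j=z^{N^j}$. Then $g_N$ is an analytic polynomial with $\|g_N-f\|_\infty\le\eta$.

For any fixed trigonometric polynomial, the substitution sends distinct monomials to distinct monomials once $N$ is large. It then preserves all coefficient norms and the constant coefficient. This applies to $F-f$, $\Psi$, $\Psi-\phi$, and to $F^m\Psi$ for each fixed $m$. In addition, $|g_N^m\psi_N|_q\le|F|_1^m|\Psi|_1$ for all $N$ and $m$. Dominated convergence gives $\mathcal E_r(g_N,\psi_N)\to\mathcal E_r(F,\Psi)$. In view of (6.2), the pair $(g_N,\psi_N)$ has all the required properties for large $N$. ∎

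### 6.2. The limit function and its translates

*Proof of Theorem 1.2.* Put $\eta_k=\varepsilon2^{-k}$ and start with $f_0=\phi_0=1$. For $k\ge1$, obtain $(f_k,\phi_k)$ from $(f_{k-1},\phi_{k-1})$ by Proposition 6.1, with
$$
\eta=\eta_k,\qquad r=\eta_{k+1}^{-q},\qquad\delta=2^{-kq}.
$$
This choice of $r$ bounds the change at the following step. Since $r\ge1$, it also bounds the term $m=1$. Thus
$$
|\phi_{k+1}-\phi_k|_q<2^{-k},\qquad|f_k\phi_k|_q<2^{-k}\qquad(k\ge1).
$$

The polynomials $f_k$ converge uniformly on $\overline{\mathbb D}$ and in $\ell^p_A$. Their limit $f$ satisfies $\|f-1\|_\infty\le\varepsilon$ and $|f-1|_p\le\varepsilon$. The sequences $\hat\phi_k$ converge in $\ell^q(\mathbb Z)$ to a sequence $c$ with $c_0=1$. By Hölder's inequality,
$$
\sum_{n\ge0}\hat f(n)\,c_{j-n}=\lim_{k\to\infty}\widehat{f_k\phi_k}(j)=0
\qquad(j\in\mathbb Z). \tag{6.5}
$$
The functional $\Lambda(a)=\sum_na_nc_{-n}$ is bounded on $\ell^p(\mathbb Z)$. By (6.5) it vanishes on every translate of $\hat f$, while its value on the constant function $1$ is one. Both conclusions follow. ∎

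**Corollary 6.2.** *For $1<p<2$, there is $F\in L^p(\mathbb R)$ whose Fourier transform is continuous and nowhere zero, and whose translates do not span a dense subspace of $L^p(\mathbb R)$.*

*Proof.* Take $f$ and $c$ as above. Let $G(x)=e^{-x^2}$, let $\chi$ be the indicator of $[0,1)$, and put
$$
F(x)=\sum_n\hat f(n)G(x-n),\qquad W(x)=\sum_nc_n\chi(x-n).
$$
Then $F\in L^p\cap L^2$, and $\hat F(\xi)=\hat G(\xi)f(e^{-i\xi})$ is continuous and has no zeros. The function $W$ is a nonzero element of $L^q$. Hölder's inequality justifies rearranging the sums in the convolution, and (6.5) gives
$$
(F*W)(x)=\sum_j\Big(\sum_n\hat f(n)c_{j-n}\Big)(G*\chi)(x-j)=0 .
$$
Integration against $W(-x)$ therefore annihilates every translate of $F$. ∎
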